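\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OT}{\mathrm{OT}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\gt}{\tilde g}
\newcommand{\mt}{\tilde m}
\newcommand{\Rt}{\tilde R}
\newcommand{\ib}{{\bar\imath}}
\newcommand{\jb}{{\bar\jmath}}
\newcommand{\abs}[1]{\lvert #1\rvert}
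\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\snorm}[1]{[\![#1]\!]}
\newcommand{\bracket}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Entropic optimal transport to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Entropic optimal transport serves as an approximation of optimal transport, but for general marginals only the first terms of the error are known. We prove that the entropic potentials and the entropic cost have complete asymptotic expansions in the regularization parameter $\eps$. This holds for general nondegenerate costs on closed manifolds, as soon as the unregularized problem has a smooth solution. The first coefficients are expressed in the Kim--McCann geometry. For real-analytic data we determine the nature of the series: the $k$th coefficient is at most $C^k(k!)^2$, this growth is attained by a dense set of data, and the truncated series is accurate to $e^{-\kappa/\sqrt\eps}$. The unregularized cost can then be recovered within $\delta$ from regularized problems with $\eps$ of order $1/\log^2(1/\delta)$. For the quadratic cost we also treat log-concave marginals on $\R^d$, and show that only even powers of $\eps$ occur past the first order.
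\end{abstract}

\tableofcontents

\section{Introduction}

Given probability measures $\mu$ on $X$ and $\nu$ on $Y$ and a cost $c(x,y)$, entropic optimal transport is the problem
\begin{equation}\label{eq:eot}
\OT_\eps=\min_\pi\int c\,d\pi+\eps\,\mathrm{KL}(\pi\,|\,\mu\otimes\nu),
\end{equation}
where $\pi$ ranges over the couplings of $\mu$ and $\nu$. The minimizer has the form $\pi^\eps=e^{(\phi^\eps(x)+\psi^\eps(y)-c(x,y))/\eps}\mu\otimes\nu$, and $\phi^\eps,\psi^\eps$ are called the entropic potentials. Sinkhorn's algorithm solves~\eqref{eq:eot} quickly when $\eps$ is not too small~\cite{Cuturi}, so it matters to know precisely how the solution differs from its limit as $\eps\to0^+$. For $c=\frac12\abs{x-y}^2$ on $\R^d$ and regular marginals one has~\cite{CT,Chizat}
\begin{multline}\label{eq:CT}
\OT_\eps=\OT_0-\frac{d\eps}2\log(2\pi\eps)-\frac\eps2\Big(\int\mu\log\mu+\int\nu\log\nu\Big)\\+\frac{\eps^2}8\int_0^1I(\mu_t)\,dt+o(\eps^2),
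\end{multline}
where $I$ is the Fisher information and $\mu_t$ is the displacement interpolation.

For general costs the value has been expanded up to $o(\eps)$~\cite{Pal,NPPT}, see also~\cite{CPT}. The potentials are known to converge~\cite{NW}. For the quadratic cost, their first correction was derived heuristically in~\cite{Mordant} and established in $L^2$, for log-concave marginals, in~\cite{MP}. Expansions of any order in $L^2$ are obtained in~\cite{YKS} for the heat kernel cost on the torus, when the two marginals are at distance $O(\eps)$ from each other, so that the limiting map is the identity. For fixed $\mu\ne\nu$, even the $O(\eps^4)$ remainder needed for Richardson extrapolation of the Sinkhorn divergence was left as an assumption in~\cite[Section 4]{Chizat}. Léger and Vialard~\cite{LV} developed a geometric Laplace formula with the expansion of the potentials in view, and postponed that application. A first-order expansion of the potentials and a second-order expansion of the value were announced in a seminar~\cite{LegerTalk}, as joint work of Léger, Roussillon, Vialard and Peyré. We know of no written account, and we claim no priority for the formulas giving these two terms.

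This article deals with the whole series: whether it exists, how its coefficients are computed, and how accurate it can be. The potentials solve a system of two integral equations, each of Laplace type. The difficulty is that at $\eps=0$ the two equations become the same, so that the linearized system is not uniformly invertible. Half of the information on each coefficient appears only at the next order, as an elliptic equation. Our results can be summarized as follows.

\begin{theorem*}[Informal]
Let $X,Y$ be closed manifolds of dimension $d$. Suppose that the cost is nondegenerate along the optimal map and that the marginals and the Kantorovich potentials $\phi,\psi$ are smooth. Then, to all orders,
\begin{align*}
\phi^\eps&\sim\phi-\frac{d\eps}4\log(2\pi\eps)+\frac\eps2(w-\log\varrho)+\eps^2\alpha_1+\eps^3\alpha_2+\cdots,\\
\OT_\eps&\sim\OT_0-\frac{d\eps}2\log(2\pi\eps)-\eps\int\log\varrho\,d\mu\\
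&\quad+\frac{\eps^2}8\int\Big[\abs{\nabla\log\varrho}^2+\frac14\Rt+R+\frac13\abs h^2-\abs{KH-\nabla w}^2\Big]d\mu+e_3\eps^3+\cdots,
\end{align*}
the first expansion holding uniformly, together with its gradient. If the data are analytic, the term of order $k$ and the corresponding remainder are bounded by $C^k(k!)^2\eps^k$. For a dense set of analytic data the series diverges at exactly this rate.
\end{theorem*}

Here the graph $\Sigma$ of the optimal map is a submanifold of $X\times Y$, which carries the Kim--McCann metric, with scalar curvature $\Rt$ and para-complex structure $K$. The induced metric on $\Sigma$ has scalar curvature $R$, and $\varrho$ is the density of the optimal plan with respect to its volume. The second fundamental form and the mean curvature of $\Sigma$ are $h$ and $H$, and $\nabla w$ is the projection of $KH$ on gradients in $L^2(\mu)$.

The rate $(k!)^2$ is not the rate $k!$ of a Laplace integral with analytic phase. It is produced by the marginal constraints. On the torus, the linearized problem involves the Fourier multipliers $(1\pm e^{-\eps\abs\xi^2/2})^{-1}$, which have poles at $\abs\eps\approx\abs\xi^{-2}$, while analytic data have Fourier coefficients of size $e^{-\kappa\abs\xi}$. This suggests the accuracy $e^{-\kappa/\sqrt\eps}$, which we prove. In practical terms, $O(\log(1/\delta))$ regularized problems with $\eps\approx1/\log^2(1/\delta)$ determine $\OT_0$ within $\delta$. One step of extrapolation based on~\eqref{eq:CT} requires $\eps$ to be a power of $\delta$.

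Several tools come from other subjects. Combining a formal solution of high order with a stability estimate that loses powers of $\eps$ is a familiar scheme, used for instance for balanced metrics in~\cite{Donaldson}. Our analytic norms rest on the parameter trick of~\cite{Angenent}, and their widths shrink with the order as in~\cite{Neishtadt}. The passage from one divergent series to almost all follows~\cite{PerezMarco}.

Section~\ref{sec:geometry} sets up the Laplace operators of the problem. The expansion is proved in Section~\ref{sec:main}, and the analytic case in Section~\ref{sec:analytic}. Section~\ref{sec:examples} contains examples, including log-concave marginals on $\R^d$. Domains with boundary and discontinuous optimal maps are not treated.

\paragraph{Notation.} As in~\cite{LV}, unbarred indices refer to $x$ and barred indices to $y$, subscripts on $c$ and $u$ denote derivatives, $c^{i\jb}$ is the inverse of $c_{i\jb}$, and repeated indices are summed. A measure and its density in coordinates are denoted by the same letter, and $(f_1\oplus f_2)(x,y)=f_1(x)+f_2(y)$. The positive constants $C$ (large) and $\kappa$ (small) may change from line to line and never depend on $\eps$.

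\section{Laplace operators in the Kim--McCann geometry}\label{sec:geometry}

Except in Section~\ref{sec:logconcave}, we work in the following setting.

\begin{assumption}\label{ass}
\leavevmode
\begin{enumerate}[(i)]
\item $X,Y$ are closed connected smooth manifolds of dimension $d$, the probability measures $\mu,\nu$ have smooth positive densities, and $c$ is Lipschitz.
\item There are smooth functions $\phi,\psi$ such that $u=c-\phi\oplus\psi$ is nonnegative and $\Sigma=\{u=0\}$ is the graph of a diffeomorphism $T\colon X\to Y$ with $T_\#\mu=\nu$.
\item $c$ is smooth near $\Sigma$, and $D^2_{xy}c$ is nondegenerate on $\Sigma$.
\end{enumerate}
\end{assumption}

Then $T$ is the optimal map and $\OT_0=\int\phi\,d\mu+\int\psi\,d\nu$. No curvature condition is imposed on $c$.

\begin{example}[The squared distance]\label{ex:dist}
Let $c=\frac12\dist^2$ on a closed connected Riemannian manifold. Then (ii) and (iii) hold as soon as the Kantorovich potentials are smooth. Indeed, if $u(x,y)=0$ then $c(\cdot,y)$ is touched from below at $x$ by a smooth function, which excludes the cut locus~\cite[Proposition 2.5]{CMS}. Hence $y=\exp_x(-\nabla\phi(x))$ and $x=\exp_y(-\nabla\psi(y))$. The potentials are smooth for all smooth positive densities on flat tori~\cite{Cordero} and round spheres~\cite{Loeper}, and on every manifold when $\mu=\nu$.
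\end{example}

We use the following standard facts~\cite{Nutz}. The entropic potentials exist, they are unique up to $(\phi^\eps+\lambda,\psi^\eps-\lambda)$, and $\OT_\eps=\int\phi^\eps d\mu+\int\psi^\eps d\nu$. They satisfy $e^{-\phi^\eps(x)/\eps}=\int e^{(\psi^\eps(y)-c(x,y))/\eps}d\nu(y)$ and the symmetric equation, so they are Lipschitz uniformly in $\eps$. Set
\[
\alpha^\eps=\frac{\phi^\eps-\phi}\eps+\frac d4\log(2\pi\eps),\qquad\beta^\eps=\frac{\psi^\eps-\psi}\eps+\frac d4\log(2\pi\eps),
\]
and fix the free constant by $\int\alpha^\eps d\mu=\int\beta^\eps d\nu$. Then
\begin{align}
\pi^\eps&=(2\pi\eps)^{-d/2}e^{-u/\eps+\alpha^\eps\oplus\beta^\eps}\,\mu\otimes\nu,\label{eq:plan}\\
\OT_\eps&=\OT_0-\frac{d\eps}2\log(2\pi\eps)+\eps\Big(\int\alpha^\eps d\mu+\int\beta^\eps d\nu\Big).\label{eq:value}
\end{align}
Unless stated otherwise we identify $Y$ with $X$ by means of $T$. Thus $X=Y=M$, $\nu=\mu$, and $\Sigma\cong M$ is the diagonal. Near $\Sigma$ we use the same chart for $x$ and $y$.

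\subsection{Review of the Kim--McCann metric}

The following material is taken from~\cite{KM} and~\cite[Section 2]{LV}. The Kim--McCann metric $\gt=\bracket{\cdot,\cdot}$ is defined near $\Sigma$ by the quadratic form $(\xi,\eta)\mapsto-D^2_{xy}c(\xi,\eta)$. We write $\Rt$ for its scalar curvature, $\tilde\nabla$ for its connection, $\tilde\Delta=-4c^{i\jb}\partial_{i\jb}$ for its Laplacian, and $\mt=\abs{\det c_{i\jb}}\,dx\,dy$. On $\Sigma$ it induces the Riemannian metric
\[
g_{ij}=u_{ij}=u_{\ib\jb}=-c_{i\jb},
\]
with volume $m$, scalar curvature $R$, gradient $\nabla$, Laplacian $\Delta$ and norm $\abs\cdot$. In coordinates $\mt=m^2$ on $\Sigma$. We put
\[
\varrho=\frac{d\mu}{dm},\qquad\dv_\mu Z=\varrho^{-1}\dv(\varrho Z),\qquad L=\dv_\mu\nabla.
\]
The operator $L$ is symmetric in $L^2(\mu)$ and invertible on smooth functions of mean zero.

The vectors $t_i=\partial_i+\partial_\ib$ and $n_i=\partial_i-\partial_\ib$ span the tangent and normal bundles of $\Sigma$, and $\bracket{t_i,t_j}=g_{ij}=-\bracket{n_i,n_j}$. The map $K(\xi,\eta)=(\xi,-\eta)$ exchanges $t_i$ and $n_i$. If $h$ is the second fundamental form and $H$ its trace, then $KH$ is a vector field on $M$. We have $\abs{KH}^2=-\bracket{H,H}$, and we write $\abs h^2=-\bracket{h,h}\ge0$.

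Two identities will be needed:
\begin{equation}\label{eq:HR}
g(KH,t_i)=\tfrac12(\partial_i-\partial_\ib)\log\mt,\qquad\Rt=-\tilde\Delta\log\mt.
\end{equation}
For the first, in our charts $h^k_{ij}=\frac12(\tilde\Gamma^k_{ij}-\tilde\Gamma^{\bar k}_{\ib\jb})$, the tensor $h_{ijk}$ is totally symmetric, and $\tilde\Gamma^j_{ij}=\partial_i\log\mt$. For the second, $\Rt=8c^{i\jb}c^{\bar k\ell}\Rt_{i\jb\bar k\ell}$, and
\[
2c^{\bar k\ell}\Rt_{i\jb\bar k\ell}=c^{\bar k\ell}\big(c_{i\jb\bar k\ell}-c_{i\ell\bar s}c^{\bar st}c_{\jb\bar kt}\big)=\partial_{i\jb}\log\mt.
\]

Finally, the geometric Laplace formula~\cite[Theorem 3.1]{LV} states that for smooth $f$ supported near $\Sigma$,
\begin{multline}\label{eq:LV}
\iint\frac{e^{-u/\eps}}{(2\pi\eps)^{d/2}}f\,d\mt=\int_\Sigma f\,dm+\eps\int_\Sigma\Big[-\frac18\tilde\Delta f+\frac14\tilde\nabla_Hf\\
+f\Big(\frac3{32}\Rt-\frac18R-\frac1{24}\abs h^2+\frac18\abs{KH}^2\Big)\Big]dm+O(\eps^2).
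\end{multline}
It is proved there on domains of $\R^d$, with a boundary term. A partition of unity gives~\eqref{eq:LV}.

\subsection{The Laplace operators}

Given smooth functions $\alpha,\beta$ on $M$, let
\begin{equation}\label{eq:Aeps}
\cA_\eps f(x)=\int_M\frac{e^{-u(x,y)/\eps}}{(2\pi\eps)^{d/2}}\,e^{\alpha(x)+\beta(y)}f(y)\,d\mu(y).
\end{equation}
A star denotes the adjoint in $L^2(\mu)$.

\begin{lemma}\label{lem:laplace}
There are differential operators $A_j$ of order at most $2j$ such that, for smooth $f$ and every $J$, uniformly on $M$,
\[
\cA_\eps f=\sum_{j<J}\eps^jA_jf+O(\eps^J),\qquad\cA^*_\eps f=\sum_{j<J}\eps^jA^*_jf+O(\eps^J).
\]
Moreover $A_0=\varrho e^{\alpha+\beta}$, and $A_j-A_0(\Delta/2)^j/j!$ has order less than $2j$.
\end{lemma}

\begin{proof}
The points $y$ away from $x$ contribute $O(e^{-\kappa/\eps})$. The Morse lemma with parameters gives, locally in $x$, coordinates $y=y(x,z)$ with $y(x,0)=x$ and $u(x,y(x,z))=\frac12\abs z^2$. Let $\mathcal J(x,z)\,dz$ be the pull-back of $e^{\alpha(x)+\beta(y)}d\mu(y)$. Taylor's formula in $z$ gives the first expansion, with
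\begin{equation}\label{eq:Aj}
A_jf(x)=\frac1{2^jj!}\Delta_z^j\big[\mathcal J(x,z)f(y(x,z))\big]_{z=0}.
\end{equation}
Since $D_zy(x,0)$ is an isometry from $\R^d$ to $(T_xM,g)$, we obtain $A_0$ and the principal parts. The operator $\cA_\eps^*$ is of the same type, and its coefficients are identified by expanding $\int f'\cA_\eps f\,d\mu=\int f\cA_\eps^*f'\,d\mu$.
\end{proof}

\subsection{The first-order operator}

For a smooth function $w$ define
\begin{equation}\label{eq:E}
\cE(w)=\frac18\int_M\Big[\abs{\nabla\log\varrho}^2+\frac14\Rt+R+\frac13\abs h^2-\abs{KH-\nabla w}^2\Big]d\mu.
\end{equation}

\begin{lemma}\label{lem:A1}
Let $\alpha=\frac12(w-\log\varrho)$ and $\beta=\frac12(-w-\log\varrho)$. Then $A_0=1$ and $A_1=\frac12L+Z\cdot\nabla+q$, where the vector field $Z$ and the function $q$ satisfy
\[
\int q\,d\mu=-\cE(w),\qquad\dv_\mu Z=\tfrac12\dv_\mu(KH-\nabla w).
\]
\end{lemma}

\begin{proof}
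The form of $A_0$ and $A_1$ follows from Lemma~\ref{lem:laplace}. The integral $\int q\,d\mu=\int A_11\,d\mu$ is the coefficient of $\eps$ in~\eqref{eq:LV} when, near $\Sigma$,
\[
f=e^F,\qquad F=\alpha(x)+\log\mu(x)+\beta(y)+\log\mu(y)-\log\mt(x,y).
\]
On $\Sigma$ we have $f=\varrho$. Let $\vartheta$ be the vector field on $M$ with $g(\vartheta,t_i)=(\partial_i-\partial_\ib)F$. By~\eqref{eq:HR}, $\vartheta=\nabla w-2KH$ and $\tilde\Delta F=\Rt$. Therefore
\[
\tilde\Delta f=\varrho\big(\Rt+\abs{\nabla\log\varrho}^2-\abs\vartheta^2\big),\qquad\tilde\nabla_Hf=\varrho\,g(KH,\vartheta).
\]
Substituting in~\eqref{eq:LV} and completing the square $\abs{\vartheta+KH}^2$ gives $-\cE(w)$.

Replacing $w$ by $w+2t\xi$ replaces $A_1$ by $e^{t\xi}A_1e^{-t\xi}$. We differentiate the identity $\int A_11\,d\mu=-\cE(w)$ at $t=0$. The left side gives $\int(\xi A_11-A_1\xi)\,d\mu=\int\xi\dv_\mu Z\,d\mu$. The right side gives $\frac12\int\xi\dv_\mu(KH-\nabla w)\,d\mu$.
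\end{proof}

\section{Geometric expansion of the potentials}\label{sec:main}

\subsection{The main result}

From now on $w$ is the solution of
\begin{equation}\label{eq:w}
Lw=\dv_\mu(KH),\qquad\int w\,d\mu=0.
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that Assumption~\ref{ass} holds. There are smooth functions $\alpha_k,\beta_k$, $k\ge0$, with the following property. For every $n$, and every $l\ge1$ such that $c\in W^{l,\infty}(X\times Y)$, there is $C$ such that for $0<\eps\le1$,
\begin{equation}\label{eq:main}
\Big\|\alpha^\eps-\sum_{k<n}\eps^k\alpha_k\Big\|_{W^{l,\infty}}+\Big\|\beta^\eps-\sum_{k<n}\eps^k\beta_k\Big\|_{W^{l,\infty}}\le C\eps^n.
\end{equation}
Consequently, with $e_{k+1}=\int(\alpha_k+\beta_k)\,d\mu$,
\[
\OT_\eps=\OT_0-\frac{d\eps}2\log(2\pi\eps)+\sum_{k=1}^ne_k\eps^k+O(\eps^{n+1}).
\]
The first coefficients are
\[
\alpha_0=\tfrac12(w-\log\varrho),\quad\beta_0=\tfrac12(-w-\log\varrho),\quad e_1=-\int\log\varrho\,d\mu,\quad e_2=\cE(w).
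\]
\end{theorem}

The value $l=1$ is always allowed, so the theorem also expands the gradients of the potentials in the uniform norm. For globally smooth costs the expansion holds in $C^\infty$. The proof gives an explicit recursion, with one equation of the form $Lv=F$ to solve at each order.

\begin{remark}
The last term of $e_2$ is the squared norm of the divergence-free part of $KH$. If $\mt$ is the product of a density on $X$ and a density on $Y$, as for the quadratic cost, then $KH$ is a gradient by~\eqref{eq:HR}. In that case this term vanishes and $\nabla\alpha_0$ is a local expression. For a general cost, already the first correction to the potentials requires solving the global equation~\eqref{eq:w}.
\end{remark}

\subsection{Proof of the main result}

Henceforth $\cA_\eps$ and $A_j$ are defined with $\alpha=\alpha_0$ and $\beta=\beta_0$. By Lemma~\ref{lem:A1} and~\eqref{eq:w},
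\begin{equation}\label{eq:A1}
A_0=1,\quad A_1=\tfrac12L+Z\cdot\nabla+q,\quad A_1^*=\tfrac12L-Z\cdot\nabla+q,\quad\dv_\mu Z=0.
\end{equation}
In the unknowns $a=e^{\alpha^\eps-\alpha_0}$ and $b=e^{\beta^\eps-\beta_0}$, the marginal constraints read $a\,\cA_\eps b=b\,\cA_\eps^*a=1$. We first solve these equations with $\cA_\eps$ replaced by the formal series $A(\eps)=\sum_j\eps^jA_j$.

\begin{prop}[Formal solution]\label{prop:formal}
There is a unique pair of formal series $a=1+\sum_{k\ge1}\eps^ka_k$ and $b=1+\sum_{k\ge1}\eps^kb_k$ with smooth coefficients such that
\begin{equation}\label{eq:formal}
a\,A(\eps)b=1,\qquad b\,A^*(\eps)a=1,
\end{equation}
and $\int a\,d\mu=\int b\,d\mu$.
\end{prop}

\begin{proof}
Write $a=1+s+v$ and $b=1+s-v$, so that $\int v\,d\mu=0$, and set
\[
S=\frac12\sum_{j\ge1}\eps^j\big(aA_jb+bA_j^*a\big),\qquad D=\sum_{j\ge2}\eps^{j-1}\big(aA_jb-bA_j^*a\big).
\]
The half-sum of the two equations is $ab=1-S$. Their difference, divided by $\eps$, is by~\eqref{eq:A1}
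\[
\tfrac12(aLb-bLa)+Z\cdot\nabla(ab)+D=0.
\]
We have $\frac12(aLb-bLa)=-Lv-sLv+vLs$. Hence~\eqref{eq:formal} is equivalent to
\begin{equation}\label{eq:fixed}
s=\tfrac12\big(v^2-s^2-S\big),\qquad Lv=vLs-sLv-Z\cdot\nabla S+D.
\end{equation}
For arbitrary $s$ and $v$, each of $vLs-sLv$, $Z\cdot\nabla S$ and $D$ has mean zero. Since $s$ and $v$ have no constant term, the coefficient of $\eps^k$ on the right-hand sides of~\eqref{eq:fixed} involves only coefficients of $s,v$ of order less than $k$. So~\eqref{eq:fixed} determines $s$ and $v$ recursively.
\end{proof}

Without the normalization, the solution is unique up to $(\lambda a,b/\lambda)$, where $\lambda=1+O(\eps)$ is a scalar series. Next we compare an approximate solution with the true one. We can afford a poor estimate, because the formal solution is available to every order.

\begin{prop}[Stability]\label{prop:stab}
Let $c\in W^{l,\infty}$ with $l\ge1$, and let $B>0$. There are $C,p,\kappa>0$ with the following property. Let $0<\eps\le1$, and let $\bar\alpha,\bar\beta$ have equal $\mu$-means and $C^{l+1}$ norms at most $B$. Suppose that
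\[
\bar\pi=(2\pi\eps)^{-d/2}e^{-u/\eps+\bar\alpha\oplus\bar\beta}\mu\otimes\mu
\]
has marginals $(1+r_1)\mu$ and $(1+r_2)\mu$ with $\abs{r_i}\le\eta$, and that $\delta:=\eps^{-2}\eta^{1/(2d+2)}\le1$. Then
\[
\norm{\alpha^\eps-\bar\alpha}_{W^{l,\infty}}+\norm{\beta^\eps-\bar\beta}_{W^{l,\infty}}\le C\eps^{-p}\big(\delta+e^{-\kappa/\eps}\big)^{1/(l+1)}.
\]
\end{prop}

\begin{proof}
Let $f_1=\alpha^\eps-\bar\alpha$, $f_2=\beta^\eps-\bar\beta$ and $z=f_1\oplus f_2$, so that $\pi^\eps=e^z\bar\pi$. The functions $f_i$ are $C/\eps$-Lipschitz. Their means are equal, and are $O(1/\eps)$ by~\eqref{eq:value}. Hence $\abs{f_i}\le C/\eps$. Comparing the marginals of $\pi^\eps$ and $\bar\pi$ gives
\begin{equation}\label{eq:entropy}
\int z(e^z-1)\,d\bar\pi=-\int f_1r_1\,d\mu-\int f_2r_2\,d\mu\le C\eta/\eps.
\end{equation}
The integrand on the left is at least $\kappa\min(z^2,1)$.

Let $\zeta$ be the maximum of $\abs{z(x,y)}$ over $\dist(x,y)\le\sqrt\eps$, and let $\zeta'=\min(\zeta,1)$. On a product of two balls of radius $\kappa\zeta'\eps$ around a maximum point we have $\abs z\ge\zeta'/2$. There we also have $u\le C\eps$, so that $\bar\pi\ge\kappa\,\mu\otimes\mu$. Thus~\eqref{eq:entropy} yields $\zeta'^2(\zeta'\eps)^{2d}\le C\eta/\eps$, whence $\zeta'\le C\eps\delta$. We claim that
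\begin{equation}\label{eq:sup}
\norm{f_1}_\infty+\norm{f_2}_\infty\le C\delta.
\end{equation}
If $\zeta\ge1$, then $1/\eps\le C\delta$ and we already know this. If $\zeta<1$, note that $\abs{f_1(x)-f_1(x')}=\abs{z(x,x')-z(x',x')}\le2\zeta$ when $\dist(x,x')\le\sqrt\eps$. Along a chain of such points, the oscillation of $f_1$ is seen to be at most $C\zeta/\sqrt\eps$, and likewise for $f_2$. The common mean is $\frac12\int z(x,x)\,d\mu$, which is at most $\zeta$ in modulus. This proves~\eqref{eq:sup}. In particular $\beta^\eps$ is bounded.

To estimate derivatives, we use
\[
e^{-\alpha^\eps(x)}=(2\pi\eps)^{-d/2}\int e^{-u(x,y)/\eps+\beta^\eps(y)}d\mu(y).
\]
Define $\alpha^\flat$ by inserting in this integral a smooth cutoff $\chi(x,y)\in[0,1]$, equal to $1$ near $\Sigma$ and supported where $u$ is smooth. Then $\alpha^\flat$ is bounded. Differentiation under the integral sign gives $\norm{\alpha^\flat}_{C^{l+1}}\le C\eps^{-p}$ and $\norm{\alpha^\eps-\alpha^\flat}_{W^{l,\infty}}\le Ce^{-\kappa/\eps}$. It remains to apply to $F=\alpha^\flat-\bar\alpha$ the interpolation inequality
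\[
\norm F_{C^l}\le C\norm F_\infty^{1/(l+1)}\norm F_{C^{l+1}}^{l/(l+1)}.
\]
The argument for $\beta^\eps$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $a^N,b^N$ be the truncations of $a,b$ at order $N$. For small $\eps$ set
\begin{equation}\label{eq:bar}
\bar\alpha=\alpha_0+\log a^N-\lambda^N,\quad\bar\beta=\beta_0+\log b^N+\lambda^N,\quad\lambda^N=\frac12\int\log\frac{a^N}{b^N}\,d\mu.
\end{equation}
These functions have equal means. For $k\le N$, their $k$th Taylor coefficients at $\eps=0$ do not depend on $N$, and we call them $\alpha_k,\beta_k$. The marginals of $\bar\pi$ have densities $a^N\cA_\eps b^N$ and $b^N\cA_\eps^*a^N$. By Lemma~\ref{lem:laplace} and~\eqref{eq:formal} both are $1+O(\eps^{N+1})$. Given $n$ and $l$, Proposition~\ref{prop:stab} with $N$ large gives~\eqref{eq:main} for small $\eps$. For $\eps$ bounded away from $0$ the left side of~\eqref{eq:main} is bounded.

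The expansion of the value follows from~\eqref{eq:value}. Finally, the terms of order $\eps$ in~\eqref{eq:formal} give $\alpha_1+\beta_1=a_1+b_1=-q$, so that $e_2=\cE(w)$ by Lemma~\ref{lem:A1}.
\end{proof}

\section{Expansion with quantitative remainder}\label{sec:analytic}

\subsection{Statement of the results}

We say that the data are \emph{analytic} if Assumption~\ref{ass} holds, $X,Y,\mu,\nu$ are real-analytic, and $c$ is real-analytic near $\Sigma$. Then $\phi$ is a smooth solution of an elliptic Monge--Ampère equation with analytic coefficients, so it is analytic~\cite{Morrey}. Hence so are $T$ and $\psi$.

\begin{theorem}\label{thm:gevrey}
Suppose that the data are analytic and that $c\in W^{l,\infty}$ with $l\ge1$. There is $C$ such that for all $n\ge0$ and $0<\eps\le1$,
\[
\norm{\alpha_n}_{C^l}\le C^{n+1}(n!)^2,\qquad\Big\|\alpha^\eps-\sum_{k<n}\eps^k\alpha_k\Big\|_{W^{l,\infty}}\le C^{n+1}(n!)^2\eps^n,
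\]
and likewise for $\beta^\eps$. In particular, the series for the potentials and for $\OT_\eps$, truncated at a suitable order proportional to $\eps^{-1/2}$, have an error $O(e^{-\kappa/\sqrt\eps})$.
\end{theorem}

The exponent $2$ cannot be lowered. To state this, fix a closed connected analytic manifold $M$ and let $\cD$ be the set of pairs $(u,\mu)$ such that $c=u$ and $\nu=\mu$ are analytic data with $\phi=\psi=0$ and $T=\mathrm{id}$. Every analytic problem reduces to such a pair by the identification of Section~\ref{sec:geometry}. The set $\cD$ is convex. We call a pair \emph{maximally divergent} if
\[
\limsup_{k\to\infty}\big(\abs{e_k}/(k!)^2\big)^{1/k}>0.
\]
In that case the series for the cost and for the potentials diverge for every $\eps>0$.

\begin{theorem}\label{thm:diverge}
Every $(u,\mu)\in\cD$ is an endpoint of a segment in $\cD$ of which almost every point is maximally divergent. If $u(x,y)=u(y,x)$, the segment can be chosen with $u$ fixed.
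\end{theorem}

The last sentence applies to the squared distance on every closed connected analytic Riemannian manifold. For a nonsymmetric $u$ we do not know whether it suffices to vary the marginal. Despite the divergence, the expansion gives a very accurate extrapolation.

\begin{corollary}\label{cor:extrap}
Suppose that the data are analytic. There are $\kappa,C>0$ with the following property. For $n\ge1$ let $P_n$ be the polynomial of degree at most $n$ which agrees with $\OT_\eps+\frac{d\eps}2\log(2\pi\eps)$ at the points $\eps_j=\kappa n^{-2}(1+j/n)$, $0\le j\le n$. Then $\abs{P_n(0)-\OT_0}\le C2^{-n}$. The same procedure, applied to $\phi^\eps+\frac{d\eps}4\log(2\pi\eps)$, recovers $\phi$ within $C2^{-n}$ in $W^{1,\infty}$.
\end{corollary}

\begin{proof}
At the nodes, the interpolated function differs from its Taylor polynomial of degree $n$ by at most $C^{n+1}(n!)^2(2\kappa n^{-2})^n\le C(2C\kappa)^n$. The Lagrange weights at $0$ satisfy
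\[
\sum_{j=0}^n\prod_{i\ne j}\frac{n+i}{\abs{i-j}}\le\sum_{j=0}^n\frac{(2n)^n}{j!(n-j)!}\le(4e)^n.
\]
It suffices to take $\kappa\le(16eC)^{-1}$.
\end{proof}

By the bound on the weights, the values $\OT_{\eps_j}$ are needed only to accuracy $(8e)^{-n}$, a fixed power of the final accuracy.

\subsection{Proof of Theorem~\ref{thm:gevrey}}

We need a scale of analytic norms in which $L^{-1}$ gains two derivatives with no loss of width. Embed $M$ analytically in some $\R^{d'}$~\cite{Grauert} and let $\Pi$ be the nearest-point projection onto $M$. For small $t\in\R^{d'}$ the map $\Theta_t(x)=\Pi(x+t)$ is an analytic diffeomorphism of $M$. Write $f^t=f\circ\Theta_t$. For $i\in\{0,2\}$ define
\[
\norm f_{r,i}=\sup\big\{\norm{f^t}_{C^{i,1/2}(M)}:t\in\mathbb C^{d'},\ \max\nolimits_j\abs{t_j}<r\big\}
\]
if $t\mapsto f^t$ extends holomorphically to this polydisc with values in $C^{i,1/2}(M)$, and $\norm f_{r,i}=\infty$ otherwise. An analytic function has finite norms for small $r$. Conversely, if $\norm f_{r,0}<\infty$ then $f$ is analytic and $\norm f_{C^l}\le C_{r,l}\norm f_{r,0}$. The identities below are checked for real $t$, and extend to complex $t$ by analytic continuation.

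\begin{lemma}\label{lem:norms}
There are $r_0\in(0,1]$ and $C$ such that for $0<\delta<r\le r_0$, $i\in\{0,2\}$, $j\ge1$, $J\ge0$ and $0<\eps\le1$:
\begin{enumerate}[(a)]
\item $\norm{L^{-1}f}_{r,2}\le C\norm f_{r,0}$ if $\int f\,d\mu=0$;
\item $\norm{ff'}_{r,i}\le C\norm f_{r,i}\norm{f'}_{r,i}$, and $\norm f_{r,0}+\norm{Lf}_{r,0}+\norm{Z\cdot\nabla f}_{r,0}\le C\norm f_{r,2}$;
\item $\norm{A_jf}_{r-\delta,2}\le C^jj!\,\delta^{-2j}\norm f_{r,2}$, and $\norm{A_jf}_{r-\delta,0}\le C^jj!\,\delta^{2-2j}\norm f_{r,2}$;
\item $\norm{\cA_\eps f-\sum_{j<J}\eps^jA_jf}_\infty\le C^{J+1}J!\,\eps^J\norm f_{r_0/2,2}$.
\end{enumerate}
The bounds (c) and (d) also hold for the adjoints.
\end{lemma}

\begin{proof}
We have $(Lf)^t=L_tf^t$, where the coefficients of $L_t$ are analytic in $(t,x)$. The operator $f\mapsto L_tf+\int f\,d(\Theta_t^*\mu)$ from $C^{2,1/2}$ to $C^{0,1/2}$ therefore depends holomorphically on $t$. It is invertible at $t=0$ by Schauder theory. So it has a bounded holomorphic inverse for small $t$, which maps $f^t$ to $(L^{-1}f)^t$ when $f$ has mean zero. This proves (a). It follows that $w,\alpha_0,\beta_0$ and $Z$ are analytic. After decreasing $r_0$, (b) is immediate.

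For (c), fix $x$ and a small real $t$. The map $\tau\mapsto\Theta_{t+\tau}(x)$, $\tau\in T_xM$, is a chart centered at $\Theta_t(x)$. By the analytic Morse lemma with parameters, locally in $x$ there is an analytic change of variables $\tau=\tau(t,x,z)$, with $\tau(t,x,0)=0$, such that $u(\Theta_t(x),\Theta_{t+\tau}(x))=\frac12\abs z^2$. Formula~\eqref{eq:Aj} becomes
\[
(A_jf)^t(x)=\frac1{2^jj!}\Delta_z^j\big[\mathcal J(t,x,z)f^{t+\tau(t,x,z)}(x)\big]_{z=0}=\sum_{\abs\gamma\le2j}p_{j\gamma}(t,x)\frac{\partial_t^\gamma f^t(x)}{\gamma!},
\]
where $\mathcal J$ is analytic and $p_{j\gamma}=\Delta_z^j[\mathcal J\tau^\gamma]_{z=0}/(2^jj!)$. Finitely many patches cover $M$. On each one, $\mathcal J$ and $\tau$ extend holomorphically to a fixed complex neighborhood, on which $\abs\tau\le1$. Cauchy's estimates in $z$ and $x$ give $\norm{p_{j\gamma}(t,\cdot)}_{C^{2,1/2}}\le C^j(2j)!/j!\le(4C)^jj!$. Cauchy's estimate in $t$ gives, on the polydisc of radius $r-\delta$,
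\[
\norm{\partial_t^\gamma f^t}_{C^{2,1/2}}\le\gamma!\,\delta^{-\abs\gamma}\norm f_{r,2}.
\]
There are at most $C^j$ multi-indices, and the first bound follows.

For the second bound, observe that $\partial_{t_k}f^t=Z_k(t)f^t$, where the vector field $Z_k(t)=(D\Theta_t)^{-1}\partial_{t_k}\Theta_t$ is analytic in $(t,x)$. Hence $\norm{\partial_t^\gamma f^t}_{C^{0,1/2}}\le C\norm{f^t}_{C^{2,1/2}}$ for $\abs\gamma\le2$. Applying Cauchy's estimate only to the remaining derivatives, we get $\norm{\partial_t^\gamma f^t}_{C^{0,1/2}}\le C\gamma!\,\delta^{2-2j}\norm f_{r,2}$ for $\abs\gamma\le2j$.

Part (d) is the analytic Laplace method~\cite{Sjostrand}, and we recall the argument. Take $t=0$. The function $F(z)=\mathcal J(0,x,z)f^{\tau(0,x,z)}(x)$ is holomorphic and bounded by $C\norm f_{r_0/2,2}$ on a fixed complex ball. Restrict it to a smaller real ball and extend it by zero. On all of $\R^d$, the result differs from its Taylor polynomial of degree less than $2J$ by at most $C^{J+1}\abs z^{2J}\norm f_{r_0/2,2}$. The Gaussian mean of $\abs z^{2J}$ is at most $C^{J+1}J!\,\eps^J$. The points $y$ outside the ball contribute at most $Ce^{-\kappa/\eps}\norm f_\infty$, and $e^{-\kappa/\eps}\le J!(\eps/\kappa)^J$.
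\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gevrey}]
In this proof, no constant depends on the order of truncation.

\paragraph{The formal solution.}
Fix $N\ge1$ and a small $\theta\in(0,1)$, to be chosen independently of $N$. For a formal series $f=\sum\eps^kf_k$ set
\[
\snorm f_i=\sum_{k=0}^N\Big(\frac\theta{N^2}\Big)^k\norm{f_k}_{r_k,i},\qquad r_k=r_0\Big(1-\frac k{2N}\Big).
\]
The norms $\norm\cdot_{r,i}$ increase with $r$, so parts (a) and (b) of Lemma~\ref{lem:norms} remain true for $\snorm\cdot_i$. Multiplication by $\eps^j$ allows a loss of width $\delta=jr_0/(2N)$. The first bound in (c) therefore gives
\[
\snorm{\eps^jA_jf}_2\le\Big(\frac\theta{N^2}\Big)^jC^jj!\Big(\frac{2N}{jr_0}\Big)^{2j}\snorm f_2\le(C'\theta)^j\snorm f_2\qquad(j\ge1).
\]
In the same way, the second bound in (c) with $\delta=(j-1)r_0/(2N)$ gives
\[
\snorm{\eps^{j-1}A_jf}_0\le(C'\theta)^{j-1}\snorm f_2\qquad(j\ge2).
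\]
The powers of $N$ have cancelled. For small $\theta$ we can sum over $j$, and we find $\snorm S_2+\snorm D_0\le C\theta\snorm a_2\snorm b_2$.

Let $y_n$ be the sum of the norms $\snorm\cdot_2$ of the truncations of $s$ and $v$ at order $n$. The terms of order at most $n+1$ on the right of~\eqref{eq:fixed} depend only on these truncations. Hence
\[
y_0=0,\qquad y_{n+1}\le C_1\big(y_n^2+\theta(1+y_n)^2\big).
\]
Fix a small $y_*\le\min(1,1/(2C_1))$, and then $\theta\le y_*/(8C_1)$. By induction $y_n\le y_*$ for all $n$. This gives
\begin{equation}\label{eq:ak}
\norm{a_k}_{r_0/2,2}+\norm{b_k}_{r_0/2,2}\le C(N^2/\theta)^k\qquad(k\le N).
\end{equation}
It also gives $\norm{a^N-1}_{r_0/2,2}\le y_*$ and $\norm{b^N-1}_{r_0/2,2}\le y_*$ for all complex $\eps$ with $\abs\eps\le\theta/N^2$. If $y_*$ is small enough, the functions $\bar\alpha,\bar\beta$ of~\eqref{eq:bar} are thus holomorphic in $\eps$ on this disc, and bounded in $C^{l+1}$ uniformly in $N$. By Cauchy's estimates,
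\begin{equation}\label{eq:alphaN}
\norm{\alpha_N}_{C^l}\le C\Big(\frac{N^2}\theta\Big)^N,\qquad\Big\|\bar\alpha-\sum_{k\le N}\eps^k\alpha_k\Big\|_{C^l}\le C2^{-N}\quad\text{if }\abs\eps\le\frac\theta{2N^2},
\end{equation}
and likewise for $\bar\beta$. Since $N^N\le e^NN!$, the first claim of the theorem is proved.

\paragraph{The error on the marginals.}
Let $\eps>0$ be small and take $N=\lfloor\kappa_0/\sqrt\eps\rfloor$, with $\kappa_0^2$ a small multiple of $\theta$. By~\eqref{eq:formal},
\[
a^N\cA_\eps b^N-1=\sum_{k,k'\le N}\eps^{k+k'}a_k\Big(\cA_\eps b_{k'}-\sum_{j<J}\eps^jA_jb_{k'}\Big),\qquad J=(N+1-k-k')_+.
\]
We use~\eqref{eq:ak}, Lemma~\ref{lem:norms}(d) and $J!\le(2N^2)^J$. Each term is at most $C(C\eps N^2/\theta)^{k+k'+J}$, and the exponent is at least $N+1$. For small $\kappa_0$ the sum is at most $C(N+1)^22^{-N}\le Ce^{-\kappa/\sqrt\eps}$. The other marginal is treated in the same way. Proposition~\ref{prop:stab} and~\eqref{eq:alphaN} give
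\begin{equation}\label{eq:opt}
\Big\|\alpha^\eps-\sum_{k\le N}\eps^k\alpha_k\Big\|_{W^{l,\infty}}\le Ce^{-\kappa/\sqrt\eps}.
\end{equation}
After enlarging $C$ this holds for all $\eps\le1$.

\paragraph{Truncation at any order.}
We have $e^{-\kappa/\sqrt\eps}\le(2n)!\,\kappa^{-2n}\eps^n\le C^n(n!)^2\eps^n$. It remains to bound the terms $\eps^k\norm{\alpha_k}_{C^l}\le C(\eps k^2/\theta)^k$ by which the two truncations differ. If $n\le N$, these bounds at least halve at each step from $k=n$ to $k=N$, provided $\kappa_0$ is small. Their sum is then at most twice the first one. If $n>N$, then $\eps n^2\ge\kappa_0^2$, and each term with $N<k<n$ is at most $C(\eps n^2/\kappa_0^2)^n$. In both cases the sum is at most $C^{n+1}(n!)^2\eps^n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:diverge}}

We start with a dichotomy.

\begin{lemma}\label{lem:dich}
Let $(u_p,\mu_p)$, $p\in[0,1]$, be a segment in $\cD$. The coefficients $e_k(p)$ extend holomorphically to a connected complex neighborhood $\Omega$ of $[0,1]$, independent of $k$. Either almost every point of the segment is maximally divergent, or $(\abs{e_k(p)}/(k!)^2)^{1/k}\to0$ locally uniformly on $\Omega$.
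\end{lemma}

\begin{proof}
The formal solution depends only on the germ of $u_p$ along the diagonal, so it is defined for real $p$ in a neighborhood of $[0,1]$. Fix $p_0\in[0,1]$. In the definition of $\norm\cdot_{r,i}$, require holomorphy in $(t,p)$ and take the supremum also over complex $p$ with $\abs{p-p_0}<r_0$. The objects $L_t$, $\Theta_t^*\mu_p$, $\mathcal J$ and $\tau$ are analytic in $p$ jointly with their other variables. So Lemma~\ref{lem:norms}(a)--(c) and the first step of the preceding proof apply without change. By compactness, the $e_k$ are holomorphic on some $\Omega$ and satisfy $\abs{e_k}\le C^{k+1}(k!)^2$ there.

The subharmonic functions $k^{-1}\log(\abs{e_k}/(k!)^2)$ are therefore uniformly bounded above. If the first alternative fails, they tend to $-\infty$ on a subset of $[0,1]$ of positive length. By Egorov's theorem they do so uniformly on a compact set of positive length, hence of positive capacity. The two-constants theorem~\cite{Ransford} then gives locally uniform convergence to $-\infty$ on $\Omega$.
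\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diverge}]
Suppose first that $u$ is symmetric. We look for a real analytic function $f$ of mean zero such that the second alternative fails along $\mu_p=(1+pf)\mu$.

\paragraph{The second variation.}
By symmetry $\alpha_k=\beta_k$. Let $B(\eps)=\sum\eps^jB_j$ be the Laplace series of the operator $f\mapsto(2\pi\eps)^{-d/2}\int e^{-u(\cdot,y)/\eps}f(y)\,dm(y)$. It does not depend on $p$, it is symmetric in $L^2(m)$, and $B_0=1$. Let $\varrho_p=(1+pf)\varrho$, and consider the formal series $\omega=\varrho_p\exp(\sum_{k\ge0}\eps^k\alpha_k)$. Then~\eqref{eq:formal} reads $\omega B\omega=\varrho_p$. Moreover, for $k\ge1$, $e_{k+1}(p)$ is the coefficient of $\eps^k$ in
\[
G(p)=2\int\varrho_p\log\omega\,dm.
\]
Put $P\xi=\varrho_p^{-1}\omega B(\omega\xi)$. This series of operators is symmetric in $L^2(\mu_p)$ and satisfies $P1=1$. Differentiating $\omega B\omega=\varrho_p$, we see that $\xi=\partial_p\log\omega$ solves $(1+P)\xi=f\varrho/\varrho_p$. Integration against $\mu_p$ gives $\int\xi\,d\mu_p=0$. Hence $G'(p)=2\int f\log\omega\,d\mu$ and $G''(0)=2\int f(1+P)^{-1}f\,d\mu$.

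At $p=0$ the series $P$ does not depend on $f$. Write $(1+P)^{-1}=\sum\eps^kQ_k$. We have shown that
\begin{equation}\label{eq:hess}
e_{k+1}''(0)=2q_k(f,f),\qquad q_k(f,f'):=\int fQ_kf'\,d\mu\qquad(k\ge1).
\end{equation}
The forms $q_k$ are symmetric. They are unchanged when constants are added to their arguments, since $Q_k1=0$.

\paragraph{A lower bound on $q_k$.}
By Lemma~\ref{lem:laplace}, the coefficient of $\eps^j$ in $P$ is a differential operator of order $2j$ with the same principal part as $(\Delta/2)^j/j!$. Principal symbols multiply. So $Q_k$ is a differential operator of order at most $2k$, whose part of order $2k$ is that of $\gamma_k(\Delta/2)^k$, where
\[
\frac1{1+e^z}=\sum_{k\ge0}\gamma_kz^k.
\]
This function has poles at $\pm i\pi$, so $\limsup\abs{\gamma_k}^{1/k}=1/\pi$.

Fix a nonconstant real analytic function $\chi$ on $M$. Extend $q_k$ to complex functions by bilinearity. Then $\lambda\mapsto q_k(e^{-i\lambda\chi},e^{i\lambda\chi})$ is a polynomial, in which the coefficient of $\lambda^{2k}$ is
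\[
\gamma_k(-1/2)^k\int\abs{\nabla\chi}^{2k}d\mu.
\]
By Jensen's inequality, this has modulus at least $\kappa^k$ for infinitely many $k$. For such $k$, Cauchy's estimate provides $\lambda\in\mathbb C$ with $\abs\lambda=k$ at which the polynomial has modulus at least $\kappa^kk^{2k}$.

Let $\mathcal B$ be the Banach space with norm $\norm\cdot_{r,0}$, where $r$ is so small that $\chi\in\mathcal B$. It is an algebra, so $\norm{e^{\pm i\lambda\chi}}_{r,0}\le Ce^{Ck}$. Hence, for some $\kappa_1>0$, the norms of the bounded forms $q_k/(\kappa_1^kk^{2k})$ on $\mathcal B$ are unbounded. The space $\mathcal B$ is stable under complex conjugation. By polarization and the uniform boundedness principle, there is a real $f\in\mathcal B$ with
\[
\sup_k\frac{\abs{q_k(f,f)}}{\kappa_1^kk^{2k}}=\infty.
\]
We may subtract its mean and rescale it so that $\abs f\le\frac12$.

\paragraph{Conclusion.}
For this $f$, the second alternative of Lemma~\ref{lem:dich} would contradict~\eqref{eq:hess}, by Cauchy's estimate for $e_{k+1}''(0)$. So $(u,\mu_p)$ is maximally divergent for almost every $p\in[0,1]$.

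For a general $(u,\mu)$, let $u_s(x,y)=\frac12(u(x,y)+u(y,x))$. By the symmetric case there is a maximally divergent pair $(u_s,\mu')\in\cD$. On the segment from $(u,\mu)$ to $(u_s,\mu')$, the second alternative fails at an endpoint. So the first one holds.
\end{proof}

\section{Examples}\label{sec:examples}

We first evaluate $e_2$ in two cases where it can be checked against the classical Laplace method. We then turn to the quadratic cost, for which the series has an additional symmetry.

\subsection{A translation invariant cost}

On the circle $\R/\mathbb Z$, take $\mu=\nu$ uniform and $c(x,y)=U(x-y)$. We assume that $U$ is smooth and positive except at $0$, where $U(z)=\frac12z^2+\frac\sigma6z^3+\frac\tau{24}z^4+\cdots$. Then $\varrho=1$, $R=0$ and $\abs h^2=\sigma^2$. By~\eqref{eq:HR}, $\Rt=4(\tau-\sigma^2)$ and $KH=\sigma\partial_x$. This field is divergence-free, so $w=0$ and
\[
e_2=\frac18\Big(\tau-\sigma^2+\frac{\sigma^2}3-\sigma^2\Big)=\frac\tau8-\frac{5\sigma^2}{24}.
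\]
This agrees with the Laplace expansion of $\OT_\eps=-\eps\log\int e^{-U(z)/\eps}dz$. The term $\abs{KH-\nabla w}^2$ is needed for the agreement.

\subsection{Self-transport on a Riemannian manifold}

Let $c=\frac12\dist^2$ and $\mu=\nu$. Then $g$ is the metric of the manifold and $h=0$. In normal coordinates, $c=\frac12\abs{x-y}^2-\frac16\mathrm{Riem}(x,y,x,y)$ up to terms of order five, and~\eqref{eq:HR} gives $\Rt=\frac43R$ on $\Sigma$. Therefore
\[
\alpha_0=-\frac12\log\varrho,\qquad e_2=\frac18\int\abs{\nabla\log\varrho}^2d\mu+\frac16\int R\,d\mu.
\]
When the manifold is analytic, Theorem~\ref{thm:diverge} shows that the series which starts in this way is maximally divergent for a dense set of analytic densities.

\subsection{The quadratic cost and even powers}\label{sec:even}

\begin{prop}\label{prop:even}
Let $c=\frac12\dist^2$ on a flat torus and let $\mu,\nu$ be any smooth positive densities. Up to opposite constants, $\alpha_0=-\frac12\log\mu$ and $\beta_0=-\frac12\log\nu$. Moreover $\alpha_k=\beta_k=0$ for even $k\ge2$, so that $e_k=0$ for odd $k\ge3$.
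\end{prop}

\begin{proof}
We lift to $\R^d$ and return to the original variable $y$. Near $\Sigma$ we have $u=\Phi(x)+\Phi^*(y)-x\cdot y$, where $\Phi=\frac12\abs x^2-\phi$ is smooth and strongly convex. In this proof $u$ denotes that expression on all of $\R^d\times\R^d$. Take $\alpha=-\frac12\log\mu$ and $\beta=-\frac12\log\nu$ in~\eqref{eq:Aeps}. The Monge--Ampère equation gives $\varrho^2=\mu\cdot(\nu\circ T)$, so $A_0=1$. The $A_j$ are the Laplace coefficients of $f\mapsto\mu^{-1/2}U_\eps(\nu^{1/2}f)$, where
\[
U_\eps f(x)=(2\pi\eps)^{-d/2}\int_{\R^d}e^{-u(x,y)/\eps}f(y)\,dy.
\]
For $\eps=i\hbar$ with $\hbar>0$, the operator $U_\eps$ is a rescaled Fourier transform composed with multiplications by functions of modulus one. It is therefore unitary on $L^2(\R^d)$. For $f\in C_c^\infty$, stationary phase gives an expansion of $U_{i\hbar}f$ in $L^2$ with the same coefficients as the Laplace expansion, the region of large $x$ being nonstationary. Expanding Plancherel's identity for real test functions, we obtain
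\begin{equation}\label{eq:unitary}
A^*(-\eps)A(\eps)=1.
\end{equation}
In particular $A_1=A_1^*$, so $Z=0$. By Lemma~\ref{lem:A1}, $\alpha-\beta\circ T$ equals $w$ up to a constant. This identifies $\alpha_0$ and $\beta_0$.

Let $(a,b)$ solve~\eqref{eq:formal}. By~\eqref{eq:unitary}, $b=A^*(-\eps)(1/a)$ and $a=A(-\eps)(1/b)$. Thus $(1/a(-\eps),1/b(-\eps))$ solves~\eqref{eq:formal} as well, and it equals $(\lambda a,b/\lambda)$ for a scalar series $\lambda$. The normalization $\int\alpha_k\,d\mu=\int\beta_k\,d\nu$ removes $\lambda$. Hence $\sum_{k\ge1}\eps^k\alpha_k$ and $\sum_{k\ge1}\eps^k\beta_k$ are odd in $\eps$.
\end{proof}

It follows that the Sinkhorn divergence $\OT_\eps(\mu,\nu)-\frac12\OT_\eps(\mu,\mu)-\frac12\OT_\eps(\nu,\nu)$ has an expansion $\OT_0+s_2\eps^2+s_4\eps^4+\cdots$. This proves, on the torus, the fourth-order property assumed in~\cite[Section 4]{Chizat}, and justifies Richardson extrapolation of every order. The next theorem does the same on $\R^d$.

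\subsection{Log-concave marginals}\label{sec:logconcave}

Call a smooth function on $\R^d$ \emph{tempered} if it and each of its derivatives have polynomial growth. The following result extends the first-order expansion of~\cite{MP} to all orders. It asks for smoother marginals, but makes no assumption on the Brenier map.

\begin{theorem}\label{thm:Rd}
Let $c=\frac12\abs{x-y}^2$ on $\R^d$, $\mu=e^{-V}$ and $\nu=e^{-W}$. Suppose that $V,W$ are tempered and that $D^2V,D^2W$ lie between two positive multiples of the identity. There are tempered functions $\alpha_k,\beta_k$, satisfying the conclusions of Proposition~\ref{prop:even}, such that for all $n,l$ and $p<\infty$, as $\eps\to0^+$,
\[
\Big\|\alpha^\eps-\sum_{k<n}\eps^k\alpha_k\Big\|_{W^{l,p}(\mu)}+\Big\|\beta^\eps-\sum_{k<n}\eps^k\beta_k\Big\|_{W^{l,p}(\nu)}=O(\eps^n).
\]
In particular~\eqref{eq:CT} continues as a complete expansion in even powers of $\eps$.
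\end{theorem}

\begin{proof}
We follow Section~\ref{sec:main} and keep track of the growth at infinity. The exponent $q$ below may change from line to line.

\paragraph{The Brenier potential.}
The potential $\Phi$ is smooth and $C^{-1}\le D^2\Phi\le C$~\cite{Caf92,Caf00}. The right side of the equation $\log\det D^2\Phi=W(\nabla\Phi)-V$ is thus bounded, and its gradient is $O(1+\abs x)$. We apply the interior $C^{2,\gamma}$ estimate for concave uniformly elliptic equations~\cite{CC}, and then Schauder estimates, on balls of radius $1/(1+\abs x)$. This shows that $\Phi$ is tempered, and the same holds for $\Phi^*$. So the identification by $T=\nabla\Phi$ preserves tempered functions.

\paragraph{The Laplace operators.}
Take $\alpha_0=V/2$ and $\beta_0=W/2$, shifted by opposite constants so that their means agree. With $\sigma=\sqrt\eps$ and $y=T(x)+\sigma z$,
\[
\cA_\eps f(x)=(2\pi)^{-d/2}\int e^{-u(x,y)/\sigma^2}e^{(V(x)-W(y))/2}f(y)\,dz.
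\]
Here $u(x,y)/\sigma^2=\int_0^1(1-t)D^2\Phi^*(T(x)+t\sigma z)(z,z)\,dt\ge\kappa\abs z^2$. Since $W$ is convex and $V-W\circ T$ is bounded, $V(x)-W(y)\le C+C\abs\sigma(1+\abs x)\abs z$. For tempered $f$ the integral is therefore a smooth even function of $\sigma\in[-1,1]$, and Taylor's formula gives
\begin{equation}\label{eq:lapRd}
\Big|\cA_\eps f-\sum_{j<J}\eps^jA_jf\Big|\le C\eps^J(1+\abs x)^qe^{C\eps\abs x^2}.
\end{equation}
The $A_j$ have tempered coefficients, and the same statements hold for the adjoints. The proof of~\eqref{eq:unitary} is unchanged, so~\eqref{eq:A1} holds with $Z=0$.

\paragraph{The formal solution.}
We have $L=\Phi^{ij}\partial_{ij}-\nabla W(\nabla\Phi)\cdot\nabla$, where $\Phi^{ij}$ is the inverse Hessian and gradients are Euclidean. Let $F$ be tempered with mean zero. The Poincaré inequality for $\mu$ gives a smooth solution $v\in H^1(\mu)$ of $Lv=F$.

The function $\mathcal U=1+\Phi-\min\Phi$ is comparable to $1+\abs x^2$, and $L\mathcal U\le C-\kappa\abs x^2$. So for $q\ge1$ we have $L\mathcal U^q\le-\kappa\mathcal U^q$ outside a ball. For large $q$ and $C$, the functions $\pm v-C\mathcal U^q$ are negative on this closed ball and are subsolutions outside it. Testing against their positive parts gives $\abs v\le C\mathcal U^q$. By local Schauder estimates, $v$ is tempered. The proofs of Propositions~\ref{prop:formal} and~\ref{prop:even} now apply to series with tempered coefficients.

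Let $\chi\colon\R\to[-\frac12,\frac12]$ be smooth, compactly supported and equal to the identity near $0$. Define $\bar\alpha,\bar\beta$ by~\eqref{eq:bar}, with $a^N$ replaced by $1+\chi(a^N-1)$ and $b^N$ by $1+\chi(b^N-1)$. This modifies $a^N,b^N$ and each of their derivatives by at most $C\eps^{N+1}(1+\abs x)^q$. By~\eqref{eq:lapRd}, the errors $r_1,r_2$ on the marginals are $O(\eps^{N+1})$ in $L^2(\mu)$.

\paragraph{Stability.}
The function $\Phi^\eps=\frac12\abs x^2-\phi^\eps$ is convex, and so is its counterpart in $y$. The law of $y$ given $x$ under $\pi^\eps$ is therefore strongly log-concave, uniformly in $x$ and $\eps$. Its cumulants of order $j\ge2$, which are $\eps^{j-1}D^j\Phi^\eps$, are uniformly bounded. The $\mu$-mean of $\nabla\Phi^\eps$ is the mean of $\nu$, and $\OT_\eps$ is bounded. Hence $f_1=\alpha^\eps-\bar\alpha$ and $f_2=\beta^\eps-\bar\beta$ satisfy
\begin{equation}\label{eq:apriori}
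\abs{D^jf_i}\le C\eps^{-j-2}(1+\abs x)^q\qquad(j\ge0).
\end{equation}
By the Cauchy--Schwarz inequality, the left side of~\eqref{eq:entropy} is $O(\eps^{N-1})$.

Fix $n$ and $\Lambda\ge1$, and let $\mathbb B$ be the ball of radius $\Lambda\sqrt{\log(1/\eps)}$ centered at $0$. Let $\zeta$ be the maximum of $\abs{f_1(x)+f_2(y)}$ over $x,y\in\mathbb B$ with $\abs{x-y}\le\sqrt\eps$. For small $\eps$, the $f_i$ are $\eps^{-4}$-Lipschitz within distance $1$ of $\mathbb B$. There the Lebesgue density of $\bar\pi$ is at least $\kappa\eps^{C_0\Lambda^2}$ when $\abs{x-y}\le3\sqrt\eps$, with $C_0$ independent of $N$. As in Proposition~\ref{prop:stab},
\[
\min(\zeta,1)^{2d+2}\,\eps^{8d+C_0\Lambda^2}\le C\eps^{N-1}.
\]
For $N$ large this gives $\zeta\le\eps^{n+1}$. The chain argument then gives $\abs{f_1-\lambda}+\abs{f_2+\lambda}\le C\eps^n$ on $\mathbb B$, where $\lambda=f_1(0)$.

The complement of $\mathbb B$ has measure at most $C\eps^{\kappa\Lambda^2}$. Choose $\Lambda$ large in terms of $n,l,p$, before choosing $N$. By~\eqref{eq:apriori} and the Cauchy--Schwarz inequality, this complement then contributes $O(\eps^n)$ to the $W^{l,p}(\mu)$ norms. Since $f_1,f_2$ have equal means, $\lambda=O(\eps^n)$. Finally $n$ is arbitrary, so interpolation with~\eqref{eq:apriori} on unit balls inside $\mathbb B$ gives the estimate for the derivatives.
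\end{proof}

\begin{thebibliography}{}

\bibitem[Angenent, 1990]{Angenent}
Angenent, S. (1990). Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 115:91--107.

\bibitem[Caffarelli, 1992]{Caf92}
Caffarelli, L.~A. (1992). The regularity of mappings with a convex potential. \emph{J. Amer. Math. Soc.}, 5:99--104.

\bibitem[Caffarelli, 2000]{Caf00}
Caffarelli, L.~A. (2000). Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.}, 214:547--563.

\bibitem[Caffarelli and Cabré, 1995]{CC}
Caffarelli, L.~A. and Cabré, X. (1995). \emph{Fully nonlinear elliptic equations}. American Mathematical Society.

\bibitem[Carlier et~al., 2023]{CPT}
Carlier, G., Pegon, P., and Tamanini, L. (2023). Convergence rate of general entropic optimal transport costs. \emph{Calc. Var. Partial Differential Equations}, 62.

\bibitem[Chizat et~al., 2020]{Chizat}
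Chizat, L., Roussillon, P., Léger, F., Vialard, F.-X., and Peyré, G. (2020). Faster Wasserstein distance estimation with the Sinkhorn divergence. \emph{Advances in Neural Information Processing Systems}, 33.

\bibitem[Conforti and Tamanini, 2021]{CT}
Conforti, G. and Tamanini, L. (2021). A formula for the time derivative of the entropic cost and applications. \emph{J. Funct. Anal.}, 280(11):108964.

\bibitem[Cordero-Erausquin, 1999]{Cordero}
Cordero-Erausquin, D. (1999). Sur le transport de mesures périodiques. \emph{C. R. Acad. Sci. Paris Sér. I Math.}, 329:199--202.

\bibitem[Cordero-Erausquin et~al., 2001]{CMS}
Cordero-Erausquin, D., McCann, R.~J., and Schmuckenschläger, M. (2001). A Riemannian interpolation inequality à la Borell, Brascamp and Lieb. \emph{Invent. Math.}, 146:219--257.

\bibitem[Cuturi, 2013]{Cuturi}
Cuturi, M. (2013). Sinkhorn distances: lightspeed computation of optimal transport. \emph{Advances in Neural Information Processing Systems}, 26.

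\bibitem[Donaldson, 2001]{Donaldson}
Donaldson, S.~K. (2001). Scalar curvature and projective embeddings, I. \emph{J. Differential Geom.}, 59:479--522.

\bibitem[Grauert, 1958]{Grauert}
Grauert, H. (1958). On Levi's problem and the imbedding of real-analytic manifolds. \emph{Ann. of Math.}, 68:460--472.

\bibitem[Kim and McCann, 2010]{KM}
Kim, Y.-H. and McCann, R.~J. (2010). Continuity, curvature, and the general covariance of optimal transportation. \emph{J. Eur. Math. Soc.}, 12:1009--1040.

\bibitem[Léger, 2021--22]{LegerTalk}
Léger, F. (2021--22). Taylor expansions for the entropic optimal transport problem. Seminar abstract, Université Paris-Dauphine. \url{https://indico.math.cnrs.fr/event/7020/}.

\bibitem[Léger and Vialard, 2022]{LV}
Léger, F. and Vialard, F.-X. (2022). A geometric Laplace method. arXiv:2212.04376.

\bibitem[Loeper, 2011]{Loeper}
Loeper, G. (2011). Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna. \emph{Arch. Ration. Mech. Anal.}, 199:269--289.

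\bibitem[Mordant, 2024]{Mordant}
Mordant, G. (2024). The entropic optimal (self-)transport problem: limit distributions for decreasing regularization with application to score function estimation. arXiv:2412.12007.

\bibitem[Morrey, 1958]{Morrey}
Morrey, C.~B. (1958). On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I. \emph{Amer. J. Math.}, 80:198--218.

\bibitem[Mulcahy and Pal, 2026]{MP}
Mulcahy, G. and Pal, S. (2026). Diffusion approximations to Schrödinger bridges and the convergence of entropic potentials. arXiv:2609.22595.

\bibitem[Neishtadt, 1984]{Neishtadt}
Neishtadt, A.~I. (1984). The separation of motions in systems with rapidly rotating phase. \emph{J. Appl. Math. Mech.}, 48:133--139.

\bibitem[Nenna et~al., 2026]{NPPT}
Nenna, L., Pass, B., Pegon, P., and Tocquec, L. (2026). First-order $\Gamma$-expansion for entropic optimal transport with non-degenerate costs. arXiv:2610.10257.

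\bibitem[Nutz, 2021]{Nutz}
Nutz, M. (2021). \emph{Introduction to entropic optimal transport}. Lecture notes, Columbia University.

\bibitem[Nutz and Wiesel, 2022]{NW}
Nutz, M. and Wiesel, J. (2022). Entropic optimal transport: convergence of potentials. \emph{Probab. Theory Related Fields}, 184:401--424.

\bibitem[Pal, 2024]{Pal}
Pal, S. (2024). On the difference between entropic cost and the optimal transport cost. \emph{Ann. Appl. Probab.}, 34.

\bibitem[Pérez-Marco, 2003]{PerezMarco}
Pérez-Marco, R. (2003). Convergence or generic divergence of the Birkhoff normal form. \emph{Ann. of Math.}, 157:557--574.

\bibitem[Ransford, 1995]{Ransford}
Ransford, T. (1995). \emph{Potential theory in the complex plane}. Cambridge University Press.

\bibitem[Sjöstrand, 1982]{Sjostrand}
Sjöstrand, J. (1982). Singularités analytiques microlocales. \emph{Astérisque}, 95.

\bibitem[Yao et~al., 2026]{YKS}
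Yao, R., Kim, Y.-H., and Schiebinger, G. (2026). Quantitative stability of many-marginal Schrödinger bridge. arXiv:2604.15191.

\end{thebibliography}

\end{document}
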